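# A short proof of Thomassen's orientation conjecture, and a linear bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garamvölgyi, Jordán, Király and Villányi proved that every $320k^2$-connected graph has a $k$-connected orientation. We give a short, self-contained proof with the better bound $6k^2+3k$. The idea is to orient edges by the signs of a solution to one homogeneous linear system. We also give a short proof of their packing theorem for rigid subgraphs. A separate, longer argument shows that connectivity $80k$ suffices for a $k$-connected orientation.

## 1. Introduction

Graphs are finite and simple. A digraph is *$k$-connected* if it has more than $k$ vertices and remains strongly connected after deleting any set of fewer than $k$ vertices. Thomassen [12] conjectured that there is a least integer $f(k)$ such that every $f(k)$-connected graph has a $k$-connected orientation.

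**Previous results.** Necessarily $f(k)\ge 2k$, and Robbins' theorem gives $f(1)=2$. Jordán [8] proved $f(2)\le18$, and Thomassen [13] proved $f(2)=4$.

Garamvölgyi, Jordán, Király and Villányi [6] settled the conjecture with $f(k)\le320k^2$. They first show that every $10td(d+1)$-connected graph contains $t$ edge-disjoint $d$-rigid spanning subgraphs. They then orient two such subgraphs with prescribed degrees.

Bai, Bang-Jensen and Yan [1] obtained the sharp packing threshold $td(d+1)$, using Villányi's rigidity theorem [14] and a connectivity augmentation theorem. From this they derived the best previous bounds known to me: $f(k)\le(25k^2+41k-16)/2$ for $k\ge3$, and $f(k)\le(8+o(1))k^2$.

**What is new.** The main contribution is a simple proof of the following strengthening of the main theorem of [6].

**Theorem 1.** *Every $(6k^2+3k)$-connected graph has a $k$-connected orientation.*

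The whole proof is in Section 2. It needs no rigidity theory, matroids, packing theorem, concentration inequality or degree-constrained orientation theorem.

The remaining sections are supplements. Section 3 recovers the packing theorem of [6] in the following form. The constant improves on [6], but is not the sharp one of [1].

**Theorem 2.** *Every $3t\binom{d+2}{2}$-connected graph contains $t$ edge-disjoint $d$-rigid spanning subgraphs.*

Section 4 combines the new idea with classical tools to determine the order of magnitude of $f(k)$.

**Theorem 3.** *Every $80k$-connected graph has a $k$-connected orientation. Hence $f(k)=\Theta(k)$.*

We do not settle the conjecture of Jackson and Thomassen [12] that $f(k)=2k$.

**Borrowed ideas.** The random ordering in Lemma 2 and the choice of an extremal counterexample come from Villányi [14]. We need only a crude form of his estimate, which we prove. System (1) below describes the dependencies of Kalai's hyperconnectivity matroid [9] on the moment curve, studied in [3]; no result about that matroid is used. The squared polynomial in Lemma 1 comes from the classical proof that cyclic polytopes are neighbourly [5].

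## 2. The short proof

Fix $k\ge1$, and call a vertex set *small* if it has fewer than $k$ elements. Neighbours and components in a digraph refer to its underlying graph. A vertex is *simplicial* if its neighbours are pairwise adjacent.

Call a digraph $R$ *robust* if, for every small $S$, every component of $R-S$ is strongly connected. Equivalently, every arc of $R-S$ lies on a directed cycle of $R-S$.

A *circulation* on a graph is a real function with $\varphi(u,w)=-\varphi(w,u)$, vanishing on non-edges, such that $\sum_w\varphi(u,w)=0$ for every $u$. Its net flow out of any vertex set is zero. Consequently, every arc with positive flow lies on a directed cycle of such arcs.

**Lemma 1.** *Let $H$ have $n$ vertices and more than $(2k-1)n$ edges. Then some nonempty set of edges of $H$ has a robust orientation $R$ with the following property. If a vertex has between $1$ and $2k$ neighbours in $R$, then it has exactly $2k$, and no small set separates two of them in the underlying graph of $R$.*

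*Proof.* Identify the vertices with distinct real numbers. Take one unknown $\omega(u,w)=-\omega(w,u)$ for each edge, and put $\omega=0$ on non-edges. The system
$$\sum_w\omega(u,w)\,w^j=0\qquad(u\in V(H),\ 0\le j\le2k-2)\tag{1}$$
has more unknowns than equations, so it has a nonzero solution. Let $R$ be the digraph on $V(H)$ with an arc $u\to w$ whenever $\omega(u,w)>0$.

For every polynomial $g$ of degree at most $2k-2$, we have $\sum_w\omega(u,w)g(w)=0$ for all $u$. Hence
$$\omega_g(u,w)=g(u)\,\omega(u,w)\,g(w)$$
is a circulation. We make three choices of $g$.

Given a small set $S$, take $g(t)=\prod_{s\in S}(t-s)^2$. Then $\omega_g$ is positive exactly on the arcs of $R-S$. So $R$ is robust.

Now let $N$ be the set of neighbours in $R$ of a vertex $v$, where $1\le|N|\le2k$. If $|N|<2k$, choose $x\in N$ and take $g(t)=\prod_{z\in N\setminus\{x\}}(t-z)$. Then $\sum_w\omega(v,w)g(w)$ has exactly one nonzero term, which is impossible. So $|N|=2k$.

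Finally, suppose $S$ is small and two components of $R-S$ meet $N$. Then $v\in S$, and one of these components, with vertex set $A$, has $|A\cap N|\le k$. Choose $x\in A\cap N$, and take $g(t)=\prod_{z\in Z}(t-z)$, where
$$Z=\bigl(S\cup(A\cap N)\bigr)\setminus\{v,x\}.$$
Its degree is at most $2k-3$. Every edge of $R$ with exactly one end in $A$ has its other end in $S$. So $\omega_g$ is nonzero on exactly one such edge, namely $xv$. Thus the net flow out of $A$ is nonzero, a contradiction. ∎

**Lemma 2.** *Let $d\ge1$, and let $G$ have $n$ vertices, of which $q$ are not simplicial. There are an ordering of the vertices and a spanning subgraph $H$ with*
$$|E(H)|\ \ge\ dn+\frac q3-\binom{d+2}{2}\sum_v\frac1{\deg_G(v)+1}$$
*such that every vertex has either at most $d$ earlier neighbours in $H$, or exactly $d+1$, two of which are nonadjacent in $G$.*

*Proof.* For each non-simplicial $v$, fix nonadjacent neighbours $x_v,y_v$. Order the vertices uniformly at random. Call a non-simplicial $v$ *lucky* if both $x_v$ and $y_v$ precede it. This has probability $1/3$.

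Give lucky vertices quota $d+1$ and all others quota $d$. Each vertex selects as many edges to earlier neighbours as it can, up to its quota. A lucky $v$ includes $vx_v$ and $vy_v$. Let $H$ consist of the selected edges.

The number $b$ of earlier neighbours of $v$ in $G$ is uniform on $\{0,\dots,\deg_G(v)\}$. The vertex falls short of its quota by at most $\max(0,d+1-b)$, whose expectation is at most $\binom{d+2}{2}/(\deg_G(v)+1)$. So the claimed bound holds in expectation, and hence for some ordering. ∎

**Proof of Theorem 1.** Put $d=2k-1$ and $K=3\binom{d+2}{2}=6k^2+3k$. Take a $K$-connected counterexample $G$ with the fewest vertices, say $n$, and subject to this the most edges.

*$G$ is not complete.* Otherwise, arrange its vertices in a circle and direct edges from each vertex to the next $k$. After a small set is deleted, each surviving vertex still has an arc to the next surviving one. So any extension of this orientation is $k$-connected.

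*$G$ has no simplicial vertex.* Suppose $v$ is simplicial. Since $G$ is not complete, $n\ge K+2$. Any path through $v$ can be shortcut, so $G-v$ is $K$-connected and has a $k$-connected orientation. Giving $v$ at least $k$ incoming and $k$ outgoing arcs extends it to one of $G$.

All degrees are at least $K$, so Lemma 2 gives an ordering and a subgraph $H$ with more than $dn$ edges. Apply Lemma 1 to $H$ to obtain $R$, and let $v$ be the last non-isolated vertex of $R$. All its neighbours in $R$ are earlier, so there are at most $2k$ of them. By Lemma 1 there are exactly $2k=d+1$. They are therefore all the earlier neighbours of $v$ in $H$, and two of them, $x$ and $y$, are nonadjacent in $G$.

By the choice of $G$, the graph $G+xy$ has a $k$-connected orientation $D$. Delete $xy$ and reorient the edges of $R$ to agree with $R$. This gives an orientation $D'$ of $G$.

Let $S$ be small. An arc of $D-S$ missing from $D'-S$ either is the reverse of an arc of $R$ or joins $x$ and $y$. In both cases its ends lie in one component of $R-S$, by Lemma 1 in the second case. This component is strongly connected, so the arc can be replaced by a directed path in $D'-S$. Hence $D'-S$ is strongly connected. Thus $D'$ is $k$-connected, a contradiction. ∎

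## 3. The packing theorem

Let $r$ be the rank function of the generic $d$-dimensional rigidity matroid. An $n$-vertex graph is *$d$-rigid* if its rank equals $r(K_n)$. We use these classical facts (see [16]):

- $r(K_n)\le dn$.
- Adding a vertex of degree at most $d$ preserves independence. Adding one of degree at least $d$ preserves rigidity.
- Independence is preserved by an *edge split*: delete an edge $xy$ and add a vertex with $d+1$ neighbours, including $x$ and $y$.

**Proof of Theorem 2.** Put $K=3t\binom{d+2}{2}$, and let $G=(V,E)$ be a counterexample with the fewest vertices, say $n$. By the matroid union theorem [11], used for this purpose also in [1, 8], the packing fails to exist exactly when some $F\subseteq E$ satisfies
$$|E\setminus F|+t\,r(F)<t\,r(K_n).\tag{2}$$
Add every pair in the matroid closure of $F$ to both $F$ and $E$. This preserves (2), so we may assume that $F$ is closed.

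Let $a_v$ be the number of edges of $E\setminus F$ at $v$. Suppose that $a_v=0$ and that $v$ is simplicial in $(V,F)$. If $G$ is complete, then $F=E$, contrary to (2). Otherwise $G-v$ is $K$-connected, and its packing extends to $G$ since $\deg_G(v)\ge td$. So every $v$ with $a_v=0$ is non-simplicial in $(V,F)$.

Apply Lemma 2 to $(V,F)$. The resulting graph $H$ is independent, as we see by adding its vertices in order. When a vertex has $d+1$ earlier neighbours, two of them form a pair $xy\notin F$. Since $F$ is closed, we can add $xy$ while preserving independence, and then split it. Therefore $r(F)\ge|E(H)|$, and
$$|E\setminus F|+t\,r(F)-tdn\ \ge\ \sum_v\left(\frac{a_v}2+\frac t3\,\mathbf 1_{a_v=0}-\frac{K}{3(\deg_F(v)+1)}\right).$$
If $a_v=0$, then $\deg_F(v)\ge K$. If $a_v\ge1$, then $a_v(\deg_F(v)+1)\ge a_v+\deg_F(v)\ge K$. In both cases the summand is nonnegative, contradicting (2). ∎

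## 4. A linear bound

Lemma 1 will provide large vertex sets, called *bodies*, within which we can travel in every direction. We connect the bodies using about half the edges at each vertex. The unused edges then attach the remaining vertices.

### 4.1. Tools

We use three published results.

- **Mader** (see [4, Theorem 1.4.3]). A graph of average degree $\delta\ge4k$ has a $(k+1)$-connected subgraph of average degree greater than $\delta-2k$.
- **Edmonds** (see [11]). For matroids on $E$ with rank functions $r,r'$, the largest common independent set has size $\min_{X\subseteq E}\bigl(r(X)+r'(E\setminus X)\bigr)$.
- **Hind and Oellermann** [7] (see also [2]). Suppose a graph has a set of pairwise nonadjacent terminals, no two of which can be separated by deleting fewer than $a$ non-terminals. For any edge between non-terminals, either deleting it or contracting it preserves this property.

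Király and Lau [10] used the last result for rooted orientations.

Let $\mathcal B$ be a nonempty family of disjoint subsets of $V$, the bodies. For a graph $H$ on $V$, form $H^+$ by adding one terminal for each body, joined to all vertices of that body. For an orientation $D$ of $H$, define $D^+$ likewise, with the terminal edges usable in both directions. Say that $H$ *$a$-joins* the bodies if all terminals lie in one component of $H^+-S$ whenever $S\subseteq V$ and $|S|<a$.

Hypergraphs may have repeated and singleton hyperedges. A hypergraph is *$a$-edge-connected* if it stays connected after deleting fewer than $a$ hyperedges. A forest $F$ on $V$ defines a hypergraph $\mathcal H(F)$ on $\mathcal B$: each component $T$ that meets a body gives the hyperedge $h_T$ of all bodies it meets. The Hind–Oellermann theorem yields:

> **(HO)** If $H$ $a$-joins the bodies, then $H$ contains a forest $F$ such that $\mathcal H(F)$ is $a$-edge-connected.

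Indeed, delete or contract edges between non-terminals of $H^+$, discarding loops and parallel copies, until none remain. The contracted edges form $F$.

For a hypergraph $\mathcal H$ on $\mathcal B$ and a partition $\mathcal P$ of $\mathcal B$, put $e_{\mathcal H}(\mathcal P)=\sum_h(\ell_h-1)$, where $\ell_h$ is the number of classes that $h$ meets. If $\mathcal H$ is $a$-edge-connected, then
$$e_{\mathcal H}(\mathcal P)\ge\tfrac a2(|\mathcal P|-1).\tag{3}$$
For if $|\mathcal P|\ge2$, each class meets at least $a$ hyperedges with $\ell_h\ge2$, and these satisfy $\ell_h-1\ge\ell_h/2$.

For $h\subseteq\mathcal B$, let $Z(h)\subseteq\mathbb R^{\mathcal B}$ be the space of vectors supported in $h$ with coordinate sum zero. Assign to the hyperedges *generic* vectors $p_h\in\mathbb R^d$, meaning that their coordinates are algebraically independent over $\mathbb Q$. Put
$$L(\mathcal H)=\sum_h Z(h)\otimes p_h\ \subseteq\ Z(\mathcal B)\otimes\mathbb R^d.$$
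The space on the right has dimension $d(|\mathcal B|-1)$. A *relation* is a family of vectors $z_h\in Z(h)$ with $\sum_h z_h\otimes p_h=0$.

The next lemma is a form of Whiteley's theorem on scene analysis [15]. We include a proof.

**Lemma 3.** *Some partition $\mathcal P$ of $\mathcal B$ satisfies $\dim L(\mathcal H)=d(|\mathcal B|-|\mathcal P|)+e_{\mathcal H}(\mathcal P)$.*

*Proof.* The orthogonal complement $M$ of $L(\mathcal H)$ in $\mathbb R^{\mathcal B}\otimes\mathbb R^d$ consists of the maps $m:\mathcal B\to\mathbb R^d$ such that, for each $h$, the value $\langle m(B),p_h\rangle$ is constant over $B\in h$. Put two bodies in the same class of $\mathcal P$ if every $m\in M$ agrees on them.

Contract each class to a point. This does not change $M$, and we now work in the contracted hypergraph. It suffices to show that it has no nonzero relation, since then $\dim M=d|\mathcal P|-e_{\mathcal H}(\mathcal P)$.

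Suppose $(z_h)$ is a nonzero relation with as few nonzero entries as possible. We claim that
$$\sum_B z_h(B)\,m(B)=0\qquad\text{for every }h\text{ and every }m\in M.\tag{4}$$
Move $p_h$ to $p_h(t)=p_h+tq$, for an arbitrary $q\in\mathbb R^d$, and keep the other vectors fixed. By genericity, the equations defining $M$ have constant rank near $t=0$. So $m$ extends to a differentiable family of solutions $m_t$. Differentiate
$$\sum_{h'}\sum_B z_{h'}(B)\,\langle m_t(B),p_{h'}(t)\rangle=0$$
at $t=0$. The terms containing the derivative of $m_t$ cancel because $(z_h)$ is a relation. This leaves $\sum_Bz_h(B)\langle m(B),q\rangle=0$, proving (4).

Some $z_h$ is nonzero at two distinct points $B,B'$. By the definition of $\mathcal P$, some coordinate function $c$ of some $m\in M$ has $c(B)\ne c(B')$. Multiply every $z_h$ pointwise by $c-c(B)$. By (4), the result is again a relation. It is nonzero and has fewer nonzero entries, a contradiction. ∎

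### 4.2. Connecting the bodies

**Lemma 4.** *If $H$ $4k$-joins the bodies, then $H$ has an orientation $D$ such that, for every small $S\subseteq V$, all terminals lie in one strong component of $D^+-S$.*

*Proof.* We may assume $|\mathcal B|\ge2$. Take $F$ from (HO), index the hyperedges of $\mathcal H=\mathcal H(F)$ by their trees, and put $d=2k-1$. Choose generic vectors $p_T\in\mathbb R^d$ with this property:

> For every set $\mathcal S$ of fewer than $k$ trees, some linear functional $\lambda$ has $\lambda(p_T)=0$ for $T\in\mathcal S$ and $\lambda(p_T)>0$ for all other $T$.

Distinct points $(1,t,\dots,t^{2k-2})$ have this property, by the squared polynomials of Lemma 1. It survives small perturbations, because the vectors indexed by each $\mathcal S$ are linearly independent. So a generic choice exists.

For each $T$, the hypergraph $\mathcal H-h_T$ is $2d$-edge-connected. Lemma 3 and (3) give $L(\mathcal H-h_T)=Z(\mathcal B)\otimes\mathbb R^d$. Hence every $z_T\in Z(h_T)$ extends to a relation. A real vector space is not a finite union of proper subspaces, so some relation satisfies
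$$\sum_{B\in A}z_T(B)\ne0\qquad\text{for all }T\text{ and all }\varnothing\ne A\subsetneq h_T.\tag{5}$$

Trees with $|h_T|=1$ have $z_T=0$, and we ignore them. For every other $T$, attach each terminal of $h_T$ to $T$ by one edge of $H^+$. Prune the result to a tree $\widehat T$ whose leaves are exactly these terminals. The trees $\widehat T$ are edge-disjoint.

Let $\varphi_T$ be the flow on $\widehat T$ with net outflow $z_T(B)$ at each terminal $B$ and zero at other vertices. By (5), it is nonzero on every edge of $\widehat T$. Orient the edges of $H$ along these flows, and orient unused edges arbitrarily.

Given a small $S$, let $\mathcal S$ be the set of trees meeting $S$, and take $\lambda$ as above. Then $\sum_T\lambda(p_T)\varphi_T$ is a circulation, since its net outflow at a terminal $B$ is $\lambda\bigl(\sum_Tz_T(B)p_T\bigr)=0$. It follows the orientation, and its support is $\bigcup_{T\notin\mathcal S}\widehat T$, which avoids $S$. Since $\mathcal H$ is $k$-edge-connected, this support is connected and contains every terminal. It is therefore strongly connected. ∎

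### 4.3. Saving half the edges

**Lemma 5.** *If $G$ $8a$-joins the bodies, then some spanning subgraph $H$ of $G$ $a$-joins them and has $\deg_H(v)\le\lceil\deg_G(v)/2\rceil+1$ for every $v$.*

*Proof.* Take $F$ from (HO). Root its components, and repeatedly discard childless vertices that lie in no body. For each remaining vertex outside the bodies, choose one edge to a child and call it *heavy*.

The heavy edges partition $V(F)$ into downward paths, possibly single vertices. Each such path $P$ ends in a body $\beta(P)$. Write $\beta(v)=\beta(P)$ for $v\in P$. Let $E^*$ be the set of non-heavy edges of $F$, and let $E_u\subseteq E^*$ consist of those from $u$ to its children.

For $X\subseteq E^*$, let $\mathcal H_X$ have one hyperedge for each path $P$, namely
$$\{\beta(P)\}\cup\{\beta(w):u\in P,\ uw\in X\cap E_u\}.$$
The hypergraph $\mathcal H_{E^*}$ is $8a$-edge-connected. Indeed, a tree of $F$ that meets both sides of a bipartition of $\mathcal B$ has an edge $uw$ with $\beta(u),\beta(w)$ on opposite sides. This edge is not heavy, so some path in that tree gives a crossing hyperedge.

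Put $d=2a$ and choose generic $p_P\in\mathbb R^d$. Represent each edge $uw\in E_u$, where $u\in P$, by the vector $(\mathbf 1_{\beta(w)}-\mathbf 1_{\beta(P)})\otimes p_P$. This defines a matroid on $E^*$ with rank function $r(X)=\dim L(\mathcal H_X)$.

Adding an edge to $X$ increases $e_{\mathcal H_X}(\mathcal P)$ by at most one. So by (3), every partition $\mathcal P$ satisfies
$$e_{\mathcal H_X}(\mathcal P)+|E^*\setminus X|\ge2d(|\mathcal P|-1).$$
Lemma 3 now gives
$$r(X)+\tfrac12|E^*\setminus X|\ge d(|\mathcal B|-1)\qquad\text{for all }X\subseteq E^*.$$

The partition matroid that allows $\lceil|E_u|/2\rceil$ edges from each $E_u$ has rank at least $|Y|/2$ on every set $Y$. By Edmonds' theorem, some $X$ obeys these limits and has $L(\mathcal H_X)=Z(\mathcal B)\otimes\mathbb R^d$.

This $\mathcal H_X$ is $d$-edge-connected. For if $\varnothing\ne A\subsetneq\mathcal B$, summing the coordinates indexed by $A$ maps $L(\mathcal H_X)$ onto $\mathbb R^d$. The image is spanned by the vectors $p_P$ of the crossing hyperedges, so there are at least $d$ of them.

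Let $H$ consist of $X$ and the heavy edges. For each path $P$, consider the subgraph formed by $P$, the edges of $X$ descending from $P$, and the heavy paths starting at their lower ends. It is connected and meets every body in the hyperedge of $P$. Each vertex lies in at most two of these subgraphs. Thus deleting fewer than $a$ vertices damages fewer than $d$ of them, and $H$ $a$-joins the bodies.

Finally, for $v\in V(F)$ we have $|E_v|\ge\deg_F(v)-2$, so
$$\deg_H(v)\le\deg_F(v)-\lfloor|E_v|/2\rfloor\le\lceil\deg_F(v)/2\rceil+1.$$
All other vertices are isolated in $H$. ∎

### 4.4. Proof of Theorem 3

Let $G=(V,E)$ be $80k$-connected. Let $R$ be a robust orientation of a spanning subgraph of $G$ with as many edges as possible. The union of two edge-disjoint robust digraphs is robust. So by Lemma 1, every $Y\subseteq V$ spans at most $(2k-1)|Y|$ edges outside $R$.

As bodies, take a maximal family of disjoint sets, each having at least $32k$ vertices and inducing a $k$-connected subgraph of the underlying graph of $R$. Let $U$ be the set of remaining vertices.

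By Mader's theorem and maximality, every nonempty $Y\subseteq U$ spans fewer than $17k|Y|$ edges of $R$, and hence fewer than $19k|Y|$ edges of $G$. By repeatedly removing a vertex of minimum degree, we can order $U$ so that each vertex has at most $38k-1$ later neighbours in $U$. In particular $U\ne V$, so there is at least one body.

The graph $G$ $32k$-joins the bodies. Lemma 5 gives a subgraph $H$ that $4k$-joins them and omits at least $40k-1$ edges at every vertex. Orient $H$ by Lemma 4.

Each $u\in U$ has at least $2k$ edges outside $H$ leading to bodies or to earlier vertices of $U$. Direct $k$ of these into $u$ and $k$ out of $u$. Different vertices of $U$ use different edges. Complete this arbitrarily to an orientation $D$ of $G$.

Let $S\subseteq V$ be small. By Lemma 4, the terminals lie in one strong component of $D^+-S$, which also contains all surviving body vertices. By induction along the ordering, it contains $U\setminus S$ as well. So $D^+-S$ is strongly connected.

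Reorient the edges of $R$ to agree with $R$, obtaining an orientation $D'$ of $G$. Consider a directed path in $D^+-S$ between two vertices of $V\setminus S$. Each passage through a terminal, and each step along an edge of $R$, joins two vertices in the same component of $R-S$. It can therefore be replaced by a directed path in $R-S$. Hence $D'-S$ is strongly connected, and $D'$ is $k$-connected. ∎

## References

1. H. Bai, J. Bang-Jensen, J. Yan, *Sharp connectivity thresholds for mixed rigidity packings and improved bounds for highly connected orientations of graphs*, arXiv:2609.24463 (2026).
2. C. Chekuri, N. Korula, *A graph reduction step preserving element-connectivity and applications*, arXiv:0902.2795.
3. L. Crespo Ruiz, F. Santos, *Bar-and-joint rigidity on the moment curve coincides with cofactor rigidity on a conic*, arXiv:2106.08923.
4. R. Diestel, *Graph Theory*, 5th ed., Springer, 2017.
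5. D. Gale, *Neighborly and cyclic polytopes*, Proc. Sympos. Pure Math. 7 (1963), 225–232.
6. D. Garamvölgyi, T. Jordán, Cs. Király, S. Villányi, *Highly connected orientations from edge-disjoint rigid subgraphs*, Forum Math. Pi 13 (2025), e11.
7. H. R. Hind, O. Oellermann, *Menger-type results for three or more vertices*, Congr. Numer. 113 (1996), 179–204.
8. T. Jordán, *On the existence of $k$ edge-disjoint 2-connected spanning subgraphs*, J. Combin. Theory Ser. B 95 (2005), 257–262.
9. G. Kalai, *Hyperconnectivity of graphs*, Graphs Combin. 1 (1985), 65–79.
10. T. Király, L. C. Lau, *Approximate min–max theorems for Steiner rooted-orientations of graphs and hypergraphs*, J. Combin. Theory Ser. B 98 (2008), 1233–1252.
11. J. Oxley, *Matroid Theory*, 2nd ed., Oxford University Press, 2011.
12. C. Thomassen, *Configurations in graphs of large minimum degree, connectivity, or chromatic number*, Ann. New York Acad. Sci. 555 (1989), 402–412.
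13. C. Thomassen, *Strongly 2-connected orientations of graphs*, J. Combin. Theory Ser. B 110 (2015), 67–78.
14. S. Villányi, *Every $d(d+1)$-connected graph is globally rigid in $\mathbb R^d$*, arXiv:2312.02028.
15. W. Whiteley, *A matroid on hypergraphs, with applications in scene analysis and geometry*, Discrete Comput. Geom. 4 (1989), 75–95.
16. W. Whiteley, *Some matroids from discrete applied geometry*, Contemp. Math. 197 (1996), 171–311.
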